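\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Nonequilibrium fluctuations of asymmetric exclusion processes via the functional delta method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the nonequilibrium fluctuations, on the Euler time scale, of all irreducible finite-range exclusion processes on $\Z$ with nonzero drift. The initial density is an arbitrary profile bounded away from $0$ and $1$, and the result holds before and after the formation of shocks. We first show that the height function follows the solution of its Hamilton--Jacobi equation up to an error of order $n^{4/9+\eps}$, which is below the central limit scale. The functional delta method then gives the limit laws of the height function, the density field and the shock positions. The proof uses neither integrability nor a last-passage representation, and it extends to misanthrope processes with bounded occupation numbers.
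\end{abstract}

\section{Introduction}

Let $(\eta_t)$ be an exclusion process on $\Z$ whose particles attempt jumps according to a finitely supported law $p$ with mean $\gamma\ne0$. If space and time are both rescaled by $n$, the particle density converges to the entropy solution of
\begin{equation}\label{claw}
 \partial_t\rho+\partial_xf(\rho)=0,\qquad f(\rho)=\gamma\rho(1-\rho);
\end{equation}
see \cite{Rez91,BGRS}. The central limit theorem that should accompany this law of large numbers is a long-standing problem. Fluctuating hydrodynamics predicts that the dynamics creates no noise of order $\sqrt n$, so that the initial fluctuations are carried along by the linearization of (\ref{claw}). We refer to \cite{Spohn} and \cite[Chapter 11]{KL} for background.

The prediction is well understood in equilibrium \cite{FFa,Bal,Gon}, and for a single shock in the nearest-neighbor process \cite{FFb}. For general profiles it was proved by Rezakhanlou \cite{Rez02} for the totally asymmetric nearest-neighbor process, and by Sepp\"al\"ainen \cite{Sep} for Hammersley's process. Both proofs rest on an exact variational formula for the microscopic height function, which is not available for other jump laws. Much finer results exist for nearest-neighbor models that are integrable or admit special couplings \cite{BKS,ACG,ACH}, and for the equilibrium diffusivity of finite-range processes \cite{QV}. The general nonequilibrium methods of \cite{CY,JM} concern diffusive scaling. To our knowledge, the problem has remained open for every asymmetric exclusion process that is not of nearest-neighbor type.

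Our use of the delta method follows the work of Kr\"atschmer, Schied and Z\"ahle \cite{KSZ} on risk functionals, which builds on \cite{BZ}. They obtain limit laws by differentiating a functional only along a restricted set of directions, measured in a norm adapted to the input. This is called quasi-Hadamard differentiability. Their functional is a supremum of simpler ones, and its derivative is a supremum over the maximizers. In our problem the input is the initial height function, and the functional is the evolution itself. Since this functional is random, there are two tasks:
\begin{itemize}
 \item[(a)] to replace the evolution by the solution operator of a Hamilton--Jacobi equation, with an error $o(\sqrt n)$;
 \item[(b)] to differentiate this operator.
\end{itemize}
In (b) the Hopf--Lax formula takes the place of the Kusuoka representation used in \cite{KSZ}. The resulting derivative is the one found in \cite{Rez02,Sep}.

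The new result is (a). We can linearize the particle system directly only around an affine height profile, and only along perturbations that are typical for an invariant measure. But these perturbations look like Brownian paths, so they approximate any continuous shape with probability bounded below. A stationary process that happens to start from a V-shaped profile keeps this shape for a long time. It can therefore serve as a barrier for an arbitrary, nonstationary process. Combining such barriers, as in the convergence theory of monotone schemes \cite{BS}, gives the error $n^{4/9+\eps}$.

Two ingredients come from earlier work on particle systems. The equilibrium estimate is a high-probability version of the multiscale argument of Gon\c{c}alves \cite{Gon} and Gon\c{c}alves and Jara \cite{GJ}. The comparison principle is a local form of the approximate monotonicity of height functions, which goes back to Bramson and Mountford \cite{BM}; quantitative versions appear in \cite{ACH,DZ}. We prove both in the form that we need.

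Section \ref{sec:main} states the error bound (Theorem \ref{thm:rate}) and the differentiability of the evolution (Theorem \ref{thm:diff}), and illustrates their assumptions. Section \ref{sec:appl} derives the fluctuation theorem and a strong law. The main proofs are in Section \ref{sec:proofs}, and Appendix \ref{app} collects standard tools.

\section{Main results}\label{sec:main}

Fix an integer $K\ge1$. For $\eta\in\{0,\dots,K\}^\Z$ let $\eta^{x,y}$ be the configuration obtained by moving one particle from $x$ to $y$. We put $\eta^{x,y}=\eta$ if $\eta(x)=0$ or $\eta(y)=K$. We consider the Markov process with generator
\[
 \cL\psi(\eta)=\sum_{x,y\in\Z}p(y-x)\,b(\eta(x),\eta(y))\,\big(\psi(\eta^{x,y})-\psi(\eta)\big).
\]
The exclusion process is the case $K=1$, $b(i,j)=i(1-j)$. For an interval $B\subset\Z$ we write
\[
 \Gamma_B\psi(\eta):=\sum_{x,y\in B,\ |x-y|=1}\big(\psi(\eta^{x,y})-\psi(\eta)\big)^2 .
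\]

\begin{assumption}\label{ass:model}
The following conditions hold:
\begin{itemize}
 \item[(a)] The probability $p$ is supported in $[-R,R]\setminus\{0\}$ for some integer $R$, and at least one of the numbers $1,-1$ is a finite sum of points of its support.
 \item[(b)] The rate $b(i,j)\ge0$ is nondecreasing in $i$ and nonincreasing in $j$. It is positive if and only if $i>0$ and $j<K$.
 \item[(c)] There are weights $\pi(0),\dots,\pi(K)>0$ such that all product measures with identical marginals proportional to $\pi(i)e^{\theta i}$, $\theta\in\R$, are invariant. The one with mean $\rho\in(0,K)$ is denoted by $\nu_\rho$.
 \item[(d)] There is $C<\infty$ such that ${\rm Var}_\mu(\psi)\le C|B|^2E_\mu[\Gamma_B\psi]$ for all $\psi$, whenever $B$ is a finite interval and $\mu$ is the marginal of $\nu_\rho$ on $B$ conditioned on the number of particles.
\end{itemize}
\end{assumption}

For exclusion processes only the irreducibility condition (a) is a restriction; see Example \ref{ex:excl}. We write $E_\rho$ for the expectation under $\nu_\rho$, and set
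\[
 \gamma:=\sum_zzp(z),\qquad f(\rho):=\gamma\,E_\rho[b(\eta(0),\eta(1))],\qquad \chi(\rho):=E_\rho[(\eta(0)-\rho)^2].
\]
The flux $f$ is smooth on $(0,K)$.

A \emph{height function} of the process is a real-valued function $h(t,x)$ with $h(t,x)-h(t,x-1)=\eta_t(x)$ for $x\in\Z$. It decreases by one when a particle crosses the bond $(x,x+1)$ to the right, increases by one when a particle crosses to the left, and is otherwise constant in time. We extend it to $x\in\R$ by linear interpolation. Given a height function $h^n$ for each $n$, we put
\[
 H_n(t,x):=n^{-1}h^n(nt,nx).
\]

Now fix $\tau>0$ and a compact interval $I\subset(0,K)$. Let $u_0:\R\to\R$ be a Lipschitz function whose derivative $\rho_0$ takes values in $I$. We denote by $u=\cS(u_0)$ the viscosity solution on $[0,\tau]\times\R$ of
\begin{equation}\label{HJ}
 \partial_tu+f(\partial_xu)=0
\end{equation}
with initial value $u_0$. Then $\partial_xu$ is the entropy solution of the conservation law with flux $f$. We work under either of the following two assumptions.

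\begin{assumption}\label{ass:concave}
We have $f''<0$ on $I$.
\end{assumption}

\begin{assumption}\label{ass:smooth}
For some $\kappa\in(0,1)$, the function $\rho_0$ is Lipschitz with constant $1/\kappa$, and $1+\tau(f'\circ\rho_0)'\ge\kappa$ almost everywhere.
\end{assumption}

Under Assumption \ref{ass:concave}, the Hopf--Lax formula \cite{Evans} represents $u$ as a maximum of affine functionals of $u_0$:
\begin{equation}\label{HL}
 u(t,x)=\max_{\rho\in I}\Big\{u_0\big(x-tf'(\rho)\big)+t\big(\rho f'(\rho)-f(\rho)\big)\Big\}.
\end{equation}
In this case $I(t,x)$ denotes the set of maximizers. Under Assumption \ref{ass:smooth} the characteristics do not meet, $u$ is a classical solution, and we put $I(t,x):=\{\partial_xu(t,x)\}$.

\begin{theorem}\label{thm:rate}
Let Assumption \ref{ass:model} and one of Assumptions \ref{ass:concave} and \ref{ass:smooth} hold. For every $\Lambda\ge1$ there is $\Lambda'<\infty$ with the following property. For all $\eps,q>0$ there is $C<\infty$ such that, for every $n$ and every deterministic initial height function, the inequality
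\[
 \sup_{t\le\tau,\ |x|\le\Lambda}|H_n(t,x)-u(t,x)|\ \le\ \sup_{|y|\le\Lambda'}|H_n(0,y)-u_0(y)|+n^{-5/9+\eps}
\]
holds with probability at least $1-Cn^{-q}$. The constants $\Lambda'$ and $C$ depend on $u_0$ only through $I$ and, under Assumption \ref{ass:smooth}, through $\kappa$.
\end{theorem}

We prove Theorem \ref{thm:rate} in Section \ref{sec:rate}. Its uniformity in $u_0$ allows us to differentiate the evolution. The space of directions is $C(\R)$, with locally uniform convergence. For $v\in C(\R)$ and $\xi\in\R$ let
\begin{equation}\label{deriv}
 \dot\cS v(t,x,\xi):=\max_{\rho\in I(t,x)}\big\{v\big(x-tf'(\rho)\big)+\rho\,\xi\big\}.
\end{equation}
The variable $\xi$ describes a small displacement of the point of observation. We call a sequence $(r_n)\subset(0,\infty)$ \emph{admissible} if $r_n\to\infty$ and $r_n=O(n^\beta)$ for some $\beta<5/9$. In particular, $r_n=\sqrt n$ is admissible.

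\begin{theorem}\label{thm:diff}
In the setting of Theorem \ref{thm:rate}, let $\rho_0$ take values in a compact subset of the interior of $I$. Let $(r_n)$ be admissible, and suppose that the initial height functions are deterministic with $r_n(H_n(0,\cdot)-u_0)\to v$ in $C(\R)$. Then, for any joint realization of the processes, the following assertions hold almost surely:
\begin{itemize}
 \item[(i)] For all $t\in(0,\tau]$ and $x,\xi\in\R$,
 \[
  r_n\big(H_n(t,x+\xi/r_n)-u(t,x)\big)\longrightarrow\dot\cS v(t,x,\xi).
 \]
 \item[(ii)] For all $\varphi\in C_c^1(\R)$, uniformly in $t\in[0,\tau]$,
 \[
  \int\varphi'(x)\,r_n\big(H_n(t,x)-u(t,x)\big)\,dx\longrightarrow\int\varphi'(x)\,\dot\cS v(t,x,0)\,dx .
 \]
\end{itemize}
\end{theorem}

Theorem \ref{thm:diff} is proved in Section \ref{sec:diff}. At a shock the set $I(t,x)$ has several elements, and the derivative (\ref{deriv}) is not linear in $v$.

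\subsection{Illustration of Assumption \ref{ass:model}}

\begin{example}\label{ex:excl}
For an exclusion process, (b) is obvious and (c) holds with the Bernoulli product measures. Condition (d) is the classical bound on the spectral gap of the symmetric simple exclusion process on an interval; see \cite[Appendix 3]{KL}.
\end{example}

\begin{example}
For $K\ge2$ our models are the misanthrope processes of \cite{Coc}. Condition (c) holds if $b(i,j)-b(j,i)=b(i,0)-b(j,0)$ for all $i,j$, and
\[
 \pi(i)\pi(j)\,b(i,j)=\pi(i-1)\pi(j+1)\,b(j+1,i-1)\qquad(i>0,\ j<K).
\]
For the spectral gap bound (d) in such generalized exclusion models see \cite{Cap}. An example is $b(i,j)=i(K-j)$, with $\pi(i)=\binom Ki$ and $f(\rho)=\gamma\rho(K-\rho)$.
\end{example}

\subsection{Illustration of Assumptions \ref{ass:concave} and \ref{ass:smooth}}

\begin{remark}
Reflecting the lattice replaces $f$ by $-f$, so the case $f''>0$ reduces to Assumption \ref{ass:concave}. Hence, for exclusion processes with $\gamma\neq0$, our theorems hold for all times and all measurable $\rho_0$ bounded away from $0$ and $1$. Assumption \ref{ass:smooth} permits any flux, up to the first shock.
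\end{remark}

\begin{remark}
We do not treat profiles that reach the densities $0$ or $K$, nor shocks for a flux with inflection points in $I$. We also do not claim that the error $n^{4/9+\eps}$ for the unscaled height is optimal. The KPZ prediction for its exponent is $1/3$.
\end{remark}

\section{Application to nonequilibrium fluctuations}\label{sec:appl}

Throughout this section the model and $u_0$ satisfy the assumptions of Theorem \ref{thm:diff}, and $(r_n)$ is admissible. The initial height functions may now be random.

\subsection{Asymptotic distributions}

The density fluctuation field is
\[
 \cY^n_t(\varphi):=r_n\Big(\frac1n\sum_{x\in\Z}\varphi(x/n)\,\eta^n_{nt}(x)-\int\varphi(x)\,\partial_xu(t,x)\,dx\Big),\qquad\varphi\in C^1_c(\R).
\]
The points $x-tf'(\rho)$, $\rho\in I(t,x)$, are the feet of the characteristics through $(t,x)$. For fixed $t$ they are nondecreasing in $x$, and for all but countably many $x$ there is exactly one; see \cite[Section 3.4]{Evans}. We denote it by $y(t,x)$.

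\begin{theorem}\label{thm:clt}
Suppose that $r_n(H_n(0,\cdot)-u_0)$ converges in law in $C(\R)$ to a random function $\zeta$. Then
\begin{equation}\label{clt1}
 r_n\big(H_n(t,x+\xi/r_n)-u(t,x)\big)\ \stackrel{\sf d}{\longrightarrow}\ \max_{\rho\in I(t,x)}\big\{\zeta\big(x-tf'(\rho)\big)+\rho\,\xi\big\}
\end{equation}
for $t\in(0,\tau]$ and $x,\xi\in\R$. Moreover, in the Skorohod space $D[0,\tau]$,
\begin{equation}\label{clt2}
 \cY^n_\cdot(\varphi)\ \stackrel{\sf d}{\longrightarrow}\ \cY_\cdot(\varphi),\qquad \cY_t(\varphi):=-\int\varphi'(x)\,\zeta(y(t,x))\,dx .
\end{equation}
The convergence is joint for finitely many $(t,x,\xi)$ and $\varphi$.
\end{theorem}

\begin{proof}
By Skorohod's representation theorem we may assume that the initial fluctuations converge almost surely. Conditionally on the initial data, Theorem \ref{thm:diff} applies, and its part (i) gives (\ref{clt1}). Integration by parts yields
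\[
 \cY^n_t(\varphi)=-\int\varphi'(x)\,r_n\big(H_n(t,x)-u(t,x)\big)\,dx+O(r_n/n)
\]
uniformly in $t$. So part (ii) gives (\ref{clt2}).
\end{proof}

\begin{example}[Local equilibrium]\label{ex:loc}
Let the variables $\eta^n_0(x)$ be independent, where $\eta^n_0(x)$ has the marginal law of $\nu_\rho$ with $\rho=n\int_{(x-1)/n}^{x/n}\rho_0$. Normalize $h^n(0,0)=u_0(0)=0$. By the invariance principle, Theorem \ref{thm:clt} applies with $r_n=\sqrt n$ and $\zeta(y)=\int_0^y\sqrt{\chi(\rho_0)}\,dB$, where $B$ is a two-sided Brownian motion. Let $X_t$ be the generalized inverse of $y(t,\cdot)$. Fubini's theorem gives $\cY_t(\varphi)=\int\varphi(X_t(y))\,d\zeta(y)$. Thus $\cY$ is a centered Gaussian field with
\[
 \ex[\cY_s(\varphi)\cY_t(\psi)]=\int\varphi(X_s(y))\,\psi(X_t(y))\,\chi(\rho_0(y))\,dy .
\]
Under Assumption \ref{ass:smooth}, $X_t(y)=y+tf'(\rho_0(y))$, and $\cY$ solves the linearized equation $\partial_t\cY+\partial_x(f'(\partial_xu)\cY)=0$. This is the prediction recalled in the introduction.
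\end{example}

\begin{example}[Shocks]
In Example \ref{ex:loc}, suppose that $I(t,x)=\{\rho_l,\rho_r\}$ with $\rho_l<\rho_r$, and let $y_l<y_r$ be the corresponding feet. As a function of $\xi$, the limit in (\ref{clt1}) has slope $\rho_l$ to the left and slope $\rho_r$ to the right of
\[
 Z:=\frac{\zeta(y_l)-\zeta(y_r)}{\rho_r-\rho_l}.
\]
On the scale $\sqrt n$, the density is therefore a sharp step at a centered Gaussian position with variance $(\rho_r-\rho_l)^{-2}\int_{y_l}^{y_r}\chi(\rho_0(y))\,dy$. For an exclusion process with $\gamma>0$ and initial densities $\rho_l$ and $\rho_r$ on the two half-lines, this variance is
\[
 \gamma t\,\frac{\rho_l(1-\rho_l)+\rho_r(1-\rho_r)}{\rho_r-\rho_l}.
\]
Ferrari and Fontes \cite{FFb} obtained this value for nearest-neighbor jumps, with the shock located by a second-class particle.
\end{example}

\begin{example}[Dependent data]
Let $\eta_0$ be a stationary sequence with mean $\rho\in(0,K)$. Suppose that its centered partial sums, normalized by $n^\alpha$ with $\alpha\in(4/9,1)$, converge in $C(\R)$ to a process $\zeta$, for instance a fractional Brownian motion. Then Theorem \ref{thm:clt} applies with $u_0(y)=\rho y$ and $r_n=n^{1-\alpha}$. The height fluctuations converge to $\zeta(x-tf'(\rho))$, although the law of $\eta_0$ need not be invariant for the dynamics.
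\end{example}

\subsection{Strong laws}

\begin{corollary}
If $r_n(H_n(0,\cdot)-u_0)\to0$ in $C(\R)$ almost surely, then $r_n(H_n-u)\to0$ locally uniformly on $[0,\tau]\times\R$ almost surely.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:rate} with $q=2$ conditionally on the initial data, and use the Borel--Cantelli lemma.
\end{proof}

In Example \ref{ex:loc}, Hoeffding's inequality verifies the hypothesis for $r_n=n^\beta$ with $0<\beta<1/2$. For the deterministic data $h^n(0,x)=\lfloor nu_0(x/n)\rfloor$, $x\in\Z$, every $\beta\in(0,5/9)$ is allowed.

\section{Proofs}\label{sec:proofs}

We use the graphical construction. Each ordered pair $(x,y)$ carries a Poisson clock of rate $p(y-x)\max b$, and each ring has a mark that is uniform on $[0,\max b]$. At a ring, a particle moves from $x$ to $y$ if the mark is less than $b(\eta(x),\eta(y))$. The \emph{interval of the ring} is the closed interval with endpoints $x$ and $y$. Processes with different initial data use the same clocks, and initial data are independent of the clocks.

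An event holds \emph{with overwhelming probability} (w.o.p.)\ in a parameter $N$ if its complement has probability $O(N^{-q})$ for every $q$. Such bounds, and the constants $c,C\in(0,\infty)$, are always uniform in deterministic initial data, in densities $\rho\in I$, and in spatial translations. Polynomially many such events hold simultaneously w.o.p.

A \emph{tube} is a set of the form
\[
 Q=\{(s,y):\ 0\le s\le t,\ |y-x-Vs|\le L\}.
\]
Its \emph{axis} is the line $y=x+Vs$. We write $\partial Q$ for the union of its bottom $\{s=0\}$ and its two sides $\{|y-x-Vs|=L\}$.

\subsection{Auxiliary lemmas}

Jumps of length greater than one can destroy the order of two height functions. The first lemma shows that this effect is small.

\begin{lemma}\label{lem:comp}
Let $h,h'$ be two height functions. W.o.p.\ in $N$, every tube $Q\subset[0,N]\times[-N,N]$ satisfies
\[
 \sup_Q\,(h-h')\le\sup_{\partial Q}\,(h-h')+C\log^2N .
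\]
\end{lemma}

\begin{proof}
Put $D=h-h'$, which is $K$-Lipschitz in space. If $\eta(x)-\eta'(x)=k$, we say that the site $x$ carries $|k|$ discrepancies with the sign of $k$. Read from left to right, the discrepancies are the unit steps of $D$. The \emph{level} of a positive discrepancy is the value at the upper end of its step.

Suppose that a ring of $(x,y)$ moves a particle of $\eta$ but none of $\eta'$. By Assumption \ref{ass:model}\,(b) we then have $\eta(x)>\eta'(x)$ or $\eta(y)<\eta'(y)$. The same holds with $\eta,\eta'$ interchanged. So a ring that changes $D$ either moves one discrepancy between $x$ and $y$, or annihilates two opposite discrepancies at $x$ and $y$.

\emph{Step 1: labels.} By Assumption \ref{ass:model}\,(a), two sites at distance at most $R$ can be joined, in at least one direction, by a self-avoiding path whose steps lie in the support of $p$. Fix such paths in a translation invariant way, and let $R'$ bound their diameters.

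We label the positive discrepancies. When one of them moves, we reassign the labels in the interval of the ring so that their order is preserved. When one of them is about to be annihilated, we choose uniformly a positive discrepancy within distance $R'$ of it, possibly itself. We exchange the two labels, and then remove the annihilated discrepancy together with its new label.

Call a label \emph{exposed} if a negative discrepancy lies within distance $R$ of it. A surviving label changes its position or level only at a ring whose interval contains it, and then by at most $C$. If that interval contains no negative discrepancy, then $D$ is nondecreasing across it and keeps its values at both ends, so no level changes. Hence the level of a label changes only if the label was exposed just before.

\emph{Step 2: the number of level changes.} Suppose that a given label is exposed at a stopping time. Take the path joining its site and the site of a nearby negative discrepancy, and let $J$ be the convex hull of the path. Consider rings along the edges of the path, with marks below the smallest positive value of $b$. A suitable sequence of at most $C$ such rings brings both configurations on the path into the form $(0,\dots,0,i,K,\dots,K)$. Two configurations of this form are ordered. Since both signs were present on the path, an annihilation must occur on the way. Until the first annihilation the label stays in $J$, and at that moment it is removed with probability at least $c$.

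The clocks whose intervals meet $J$ have bounded total rate. So, with probability at least $c$, their next rings follow the prescribed sequence. Other rings do not change the configurations on $J$, and they can affect the label only by removing it. We have thus described a trial that involves at most $C$ level changes and removes the label with conditional probability at least $c$. The trial ends at the first annihilation on the path or the first deviation from the sequence. The next trial starts as soon as the label is exposed again. Every level change occurs during a trial. Therefore the total number of level changes of the label has an exponential tail, uniformly in the initial data.

\emph{Step 3: conclusion.} Labels make bounded jumps at a bounded rate. Hence, w.o.p., no label that starts outside $[-N^2,N^2]$ reaches $[-2N,2N]$ by time $N$. By Step 2, w.o.p.\ the level of each of the other $O(N^2)$ labels varies by at most $C\log^2N$.

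Let $m=\sup_{\partial Q}D$, and let $(s,y)\in Q$ with $D(s,y)>m$. Since $D\le m$ on the left side of $Q$, at time $s$ there is a positive discrepancy within distance one of $Q$ whose level is at least $D(s,y)-C$. Follow its label backward in time. Either it starts in the bottom of $Q$, or at some time it is within distance $C$ of a side. At that moment its level is at most $m+C$. The claim follows.
\end{proof}

The second lemma linearizes the evolution along the directions that are typical in equilibrium.

\begin{lemma}\label{lem:eq}
Let $\eta_0$ have law $\nu_\rho$ with $\rho\in I$. Put $V=f'(\rho)$ and $\bar h(t,x)=h(t,x)-\rho x+f(\rho)t$. For every $\eps>0$, w.o.p.\ in $T$,
\[
 \sup_{t\le T,\ |x|\le T}\big|\bar h(t,x+Vt)-\bar h(0,x)\big|\le T^{3/8+\eps}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:graph}\,(ii) and a union bound over integer points, it suffices to treat one pair $(t,x)$. Put $\ell=T^{3/4}$ and $\lambda=\log^2T$.

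\emph{Step 1: smoothing.} Let $\phi$ be a smooth probability density supported in $[-1,1]$, and set
\[
 \phi_s(y)=\frac1\ell\,\phi\Big(\frac{y-x-Vs}{\ell}\Big),\qquad A_s=\int\phi_s(y)\,\bar h(s,y)\,dy .
\]
By stationarity and Hoeffding's inequality, w.o.p.\ $|A_s-\bar h(s,x+Vs)|\le C\sqrt{\lambda\ell}$ for $s=0$ and $s=t$. Since $\sqrt\ell=T^{3/8}$, it remains to estimate $A_t-A_0$.

Let $j_y(\eta)$ be the net rate at which particles cross the bond $(y,y+1)$ to the right. It depends only on the sites in $[y-R,y+R]$, and $E_\rho[j_y]=f(\rho)$. Put
\[
 W_y=j_y-f(\rho)-f'(\rho)\,(\eta(y)-\rho).
\]
Dynkin's formula and the identity $\int\partial_s\phi_s\,\bar h\,dy=V\int\phi_s\,\partial_y\bar h\,dy$ give
\begin{equation}\label{dynkin}
 A_t-A_0=M_t-\int_0^t\sum_{y\in\Z}\phi_s(y)\,W_y(\eta_s)\,ds+O(T/\ell).
\end{equation}
The error term arises from replacing $O(\ell)$ local averages of $\phi_s$ by the values $\phi_s(y)$, each at a cost $O(\ell^{-2})$. The martingale $M$ has jumps bounded by $C/\ell$ and predictable quadratic variation at most $CT/\ell$. By Bernstein's inequality for martingales, $|M_t|\le T^{1/4}$ w.o.p.

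For a local function $U$, let $U_y$ be its translate by $y$, and write
\[
 \Phi(U)=\int_0^t\sum_y\phi_s(y)\,U_y(\eta_s)\,ds .
\]
By (\ref{dynkin}) we have to bound $\Phi(W_0)$.

\emph{Step 2: decomposition into scales.} For $i\ge0$ let $k_i=2^iR$ and $B_i=[-k_i,k_i]\cap\Z$, and let $m_i$ be the particle density in $B_i$. Let $\cF_i$ be generated by $m_i$ and the configuration outside $B_i$. These $\sigma$-fields decrease. Put $W^{(-1)}=W_0$ and $W^{(i)}=E_\rho[W_0\,|\,\cF_i]$, which is a function of $m_i$. Lemma \ref{lem:ens} and Taylor's formula give
\begin{equation}\label{ens}
 |W^{(i)}|\le C\big((m_i-\rho)^2+1/k_i\big).
\end{equation}
(If $m_i$ lies outside a fixed compact neighborhood of $I$ in $(0,K)$, this follows from the boundedness of $W_0$.) Choose $i_*$ such that $k_*:=k_{i_*}$ lies in $[\sqrt T,2\sqrt T)$. Then
\[
 W_0=\sum_{i=0}^{i_*}\big(W^{(i-1)}-W^{(i)}\big)+W^{(i_*)} .
\]

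The last term is centered, and by (\ref{ens}) its $L^q(\nu_\rho)$-norm is at most $C_q/k_*$ for each $q\ge2$. Its translates by multiples of $2k_*+1$ are independent. We split the sum over $y$ into residue classes and apply the Marcinkiewicz--Zygmund inequality to each. Using stationarity, we obtain
\[
 \|\Phi(W^{(i_*)})\|_{L^q}\le C_q\,T\,(k_*\ell)^{-1/2}\le C_q\,T^{3/8}.
\]
So $|\Phi(W^{(i_*)})|\le T^{3/8+\eps/2}$ w.o.p.

\emph{Step 3: the Dirichlet form.} For a local function $\psi$, the invariance of $\nu_\rho$ gives
\[
 \cE(\psi):=-E_\rho[\psi\cL\psi]=\frac12\sum_{y,z}p(z-y)\,E_\rho\big[b(\eta(y),\eta(z))\,(\psi(\eta^{y,z})-\psi(\eta))^2\big].
\]
We claim that
\begin{equation}\label{dir}
 E_\rho[\Gamma_\Z\psi]\le C\,\cE(\psi).
\end{equation}
Take a self-avoiding path $z_0,\dots,z_k$ with steps in the support of $p$, and suppose that $\eta(z_0)>0$ and $\eta(z_k)<K$. Then the transfer from $z_0$ to $z_k$ is a composition of $k$ permitted jumps. Indeed, argue by induction on $k$: make the jump from $z_0$ to $z_1$ first if $\eta(z_1)<K$, and last otherwise. Each jump changes the $\nu_\rho$-weight of a configuration by a bounded factor. By Assumption \ref{ass:model}\,(a) and the Cauchy--Schwarz inequality, this bounds the nearest-neighbor transfers in one direction. Those in the other direction are their inverses, and are bounded by a change of variables. This proves (\ref{dir}).

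\emph{Step 4: the remaining scales.} Fix $i\le i_*$ and let $U=W^{(i-1)}-W^{(i)}$. This is a bounded function of the sites in $B_i$, with $E_\rho[U|\cF_i]=0$. By (\ref{ens}) and Hoeffding's inequality, the event $\mathcal B=\{|U|\le C\lambda/k_i\}$ holds w.o.p. Put
\[
 \tilde U=U\mathbf 1_{\mathcal B}-E_\rho[U\mathbf 1_{\mathcal B}\,|\,\cF_i].
\]
Then $E_\rho|U-\tilde U|=O(T^{-q})$ for every $q$. By stationarity, $|\Phi(U)-\Phi(\tilde U)|\le1$ w.o.p.

Let $E_\rho[\psi^2]=1$ and $\bar\psi=E_\rho[\psi|\cF_i]$. We have $E_\rho[\tilde U\bar\psi^2]=0$ and $|\tilde U|\le C\lambda/k_i$. Assumption \ref{ass:model}\,(d), applied conditionally on $\cF_i$, yields
\[
 \big|E_\rho[\tilde U\psi^2]\big|=\big|E_\rho[\tilde U(\psi-\bar\psi)(\psi+\bar\psi)]\big|
 \le\frac{C\lambda}{k_i}\,\|\psi-\bar\psi\|_{L^2(\nu_\rho)}\le C\lambda\,E_\rho[\Gamma_{B_i}\psi]^{1/2}.
\]
Each bond lies in at most $Ck_i$ translates of $B_i$, and $\sum_y\phi_s(y)^2\le C/\ell$. So the Cauchy--Schwarz inequality and (\ref{dir}) give
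\[
 \Big|\sum_y\phi_s(y)\,E_\rho[\tilde U_y\psi^2]\Big|\le C\lambda\,(k_i/\ell)^{1/2}\,\cE(\psi)^{1/2}.
\]
By Lemma \ref{lem:FK}, for every $\theta\in\R$,
\[
 \log\ex\big[e^{\theta\Phi(\tilde U)}\big]\le C\theta^2\lambda^2\,Tk_i/\ell\le C\theta^2\lambda^2\,T^{3/4}.
\]
Hence $|\Phi(\tilde U)|\le\lambda^2T^{3/8}$ w.o.p. Summing over the $O(\log T)$ values of $i$ completes the proof.
\end{proof}

We now pass from typical directions to arbitrary initial data. An \emph{affine solution} with slope $\rho$ is a function $a(s,y)=\rho y-f(\rho)s+{\rm const}$.

\begin{lemma}\label{lem:barrier}
Let $\eps\in(0,1/3)$ and $T=L^{4/3-\eps}$. Let $a$ be an affine solution with slope $\rho\in I$, let $V=f'(\rho)$ and $x\in\R$, and put
\[
 Q_t=\{(s,y):\ 0\le s\le t,\ |y-x-Vs|\le L\}.
\]
Suppose that the initial height function is deterministic and that $h-a\le0$ on $Q_0$. Then, w.o.p.\ in $L$, for all $t\le T$,
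\begin{equation}\label{impl}
 \sup_{Q_t}\,(h-a)\le7\sqrt L\qquad\Longrightarrow\qquad(h-a)(t,x+Vt)\le4\sqrt L .
\end{equation}
The same statement holds with $a-h$ in place of $h-a$ throughout.
\end{lemma}

\begin{proof}
We may assume that $x\in[0,1)$. Let $h'$ be the height function of a process started from $\nu_\rho$, normalized by $(h'-a)(0,x)=\sqrt L$. Consider the event
\[
 \mathcal A=\Big\{\,0\le(h'-a)(0,y)-\frac{8|y-x|}{\sqrt L}\le2\sqrt L\ \text{ whenever }|y-x|\le L\,\Big\}.
\]
By the invariance principle and the full support of Wiener measure, $\pr[\mathcal A]\ge c$ for large $L$. The bound is uniform in $\rho$, because $I$ is compact and $\chi$ is continuous and positive on $I$.

By Lemma \ref{lem:eq}, w.o.p.\ we have $|(h'-a)(s,y+Vs)-(h'-a)(0,y)|\le\sqrt L$ for $s\le T$ and $|y-x|\le L$. If $\mathcal A$ also occurs, then
\[
 h'-a\ge0\ \text{ on }Q_0,\qquad h'-a\ge7\sqrt L\ \text{ on the sides of }Q_T,\qquad h'-a\le3\sqrt L\ \text{ on its axis}.
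\]
The premise of (\ref{impl}) then gives $h\le h'$ on $\partial Q_t$. By Lemma \ref{lem:comp} with $N=L^2$,
\[
 (h-a)(t,x+Vt)\le3\sqrt L+C\log^2L\le4\sqrt L .
\]

Let $\mathcal N$ be the event that (\ref{impl}) fails for some $t\le T$. We have shown that $\pr[\mathcal N\cap\mathcal A]=O(L^{-q})$ for every $q$. But $\mathcal N$ depends only on the clocks, and $\mathcal A$ only on the initial value of $h'$. So the two events are independent, and $\pr[\mathcal N]\le\pr[\mathcal N\cap\mathcal A]/c$. For the last assertion, define the normalization and $\mathcal A$ with $a-h'$ in place of $h'-a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}\label{sec:rate}

We call a $C^1$ solution $w$ of (\ref{HJ}) \emph{regular at scale $N$} if $\partial_xw$ takes values in $I$, is Lipschitz in $x$ with constant $1/N$, and is constant along the characteristic lines, which have velocity $f'(\partial_xw)$.

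\emph{Step 1: regular solutions.} Let $\eps\in(0,1/3)$, and let $w$ be regular at scale $N$ on a time interval $[0,t_1]$ with $t_1\le N$. With $c_0$ from Lemma \ref{lem:graph}, we claim that w.o.p.\ in $N$, uniformly in $w$,
\begin{equation}\label{reg}
 \sup_{t\le t_1,\ |x|\le N}(h-w)(t,x)\le m+N^{4/9+\eps},\qquad m:=\sup_{|y|\le c_0N}(h-w)(0,y),
\end{equation}
and that the same holds for $w-h$.

By Lemma \ref{lem:graph}\,(i) we may change the initial configuration outside $[-c_0N,c_0N]$. We make it full on the left and empty on the right. Since $I$ is a compact subset of $(0,K)$, we then have
\[
 (h-w)(0,y)\le m-c\,(|y|-c_0N)^+\qquad\text{for all }y .
\]
By Lemma \ref{lem:graph}\,(ii) there is a constant $c_1\ge1$ such that, w.o.p.,
\begin{equation}\label{outer}
 (h-w)(t,y)\le m\qquad\text{for }t\le t_1,\quad c_1N\le|y|\le3c_1N .
\end{equation}
Put
\[
 L=N^{2/3},\qquad T=L^{4/3-\eps},\qquad \Delta(t)=m\vee\sup_{|y|\le3c_1N}(h-w)(t,y).
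\]
We will show that for each fixed $t_0\le t_1$, w.o.p.,
\begin{equation}\label{step}
 \Delta(t)\le\Delta(t_0)+6\sqrt L\qquad\text{for }t_0\le t\le(t_0+T)\wedge t_1 .
\end{equation}

Condition on the evolution up to time $t_0$. For each integer $x$ with $|x|\le2c_1N$, let $a_x$ be the affine solution tangent to $w$ at $(t_0,x)$. Consider the tube of half-width $L$ around the characteristic from $(t_0,x)$, over the time interval in (\ref{step}). Since $L$ and $T$ are $o(N)$, it lies in $\{|y|\le3c_1N\}$. The functions $w$ and $a_x$ agree to first order on its axis, so that
\[
 |w-a_x|\le\frac{L^2}{2N}=\frac{\sqrt L}2\qquad\text{on the tube}.
\]
The affine solution $a=a_x+\Delta(t_0)+\sqrt L/2$ therefore satisfies $h-a\le h-w-\Delta(t_0)$ on the tube. In particular $h-a\le0$ on the bottom. By the Markov property and Lemma \ref{lem:barrier}, w.o.p.\ the implication (\ref{impl}) holds in all these tubes at once.

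Work on this event and on (\ref{outer}), and suppose that (\ref{step}) fails. Let $\sigma$ be the infimum of the times at which it fails. The function $\Delta$ is right-continuous with jumps of size at most one. Hence $\Delta(\sigma)\ge\Delta(t_0)+6\sqrt L$, while $\Delta\le\Delta(t_0)+7\sqrt L$ on $[t_0,\sigma]$. The premise of (\ref{impl}) thus holds in each tube up to time $\sigma$. It follows that, at time $\sigma$,
\[
 h-w\le\Delta(t_0)+\tfrac92\sqrt L\qquad\text{on every axis}.
\]
Neighboring axes are at most $1+CT/N\le2$ apart, and the outermost ones lie on either side of $[-c_1N,c_1N]$. Since $h-w$ is $K$-Lipschitz in space, (\ref{outer}) now gives $\Delta(\sigma)\le\Delta(t_0)+\frac92\sqrt L+2K$. For large $N$ this is a contradiction, which proves (\ref{step}).

We apply (\ref{step}) at the multiples of $T$. As $\Delta(0)=m$, this gives
\[
 \sup_{t\le t_1}\Delta(t)\le m+6\sqrt L\,\lceil N/T\rceil\le m+CN^{4/9+2\eps/3},
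\]
and (\ref{reg}) follows. For $w-h$ the argument is the same, with the initial configuration made empty on the left and full on the right.

\emph{Step 2: iteration.} Suppose that $w$ is regular at scale $N_j$ on $[s_{j-1},s_j]$ for $j=1,\dots,k$, where
\begin{equation}\label{scales}
 s_j-s_{j-1}\le N_j,\qquad N_j\ge cn^{1/3},\qquad\sum_jN_j\le Cn,\qquad k\le C\log n .
\end{equation}
We apply (\ref{reg}) with $\eps/2$ on each of these time intervals, around polynomially many spatial centers. By the Markov property we obtain, w.o.p.\ in $n$,
\begin{equation}\label{iter}
 \sup_{s_0\le s\le s_k,\ |x|\le\Lambda n}(h-w)(s,x)\le\sup_{|y|\le(\Lambda+C)n}(h-w)(s_0,y)+Cn^{4/9+\eps/2}\log n .
\end{equation}
The same holds for $w-h$.

Under Assumption \ref{ass:smooth}, the map $y\mapsto y+tf'(\rho_0(y))$ has derivative at least $\kappa$ for every $t\le\tau$. So $\partial_xu$ is Lipschitz in $x$ with constant $\kappa^{-2}$, and $w(s,y)=nu(s/n,y/n)$ is regular at scale $\kappa^2n$. A bounded number of time intervals suffices, and (\ref{iter}) proves the theorem in this case.

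\emph{Step 3: concave flux.} Let Assumption \ref{ass:concave} hold, and define
\[
 G(t,x)=\min_{\rho\in I}\{\rho x-tf(\rho)\},\qquad t\ge0 .
\]
For $t>0$ the minimizer $\rho^*(x/t)$ is unique. The function $\rho^*$ is the inverse of $f'$ on $f'(I)$ and is constant on either side of $f'(I)$, so it is Lipschitz. We have $\partial_xG=\rho^*$ and $\partial_tG=-f(\rho^*)$. Hence, for every $d>0$, the function $G$ is a solution that is regular at scale $cd$ on $\{t\ge d\}$. Formula (\ref{HL}) can be written as
\begin{equation}\label{HL2}
 u(t,x)=\max_{y\in\R}\{u_0(y)+G(t,x-y)\}.
\end{equation}
Indeed, (\ref{HL}) is the maximum over the interval $x-tf'(I)$. Since $u_0'\in I$, the function in braces is nondecreasing to the left of this interval and nonincreasing to its right.

Fix $t\le\tau$ and $|x|\le\Lambda$, and let $y^*$ be a maximizer in (\ref{HL2}). For $s\in[0,t]$ put
\[
 w^-(s,y)=u_0(y^*)+G(s,y-y^*),\qquad w^+(s,y)=u(t,x)-G(t-s,x-y).
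\]
Both functions solve (\ref{HJ}) classically for $0<s<t$. The first is a rarefaction fan from $(0,y^*)$, and the second focuses at $(t,x)$. From $u_0'\in I$ and (\ref{HL2}) we get
\begin{equation}\label{sandwich}
 w^-(0,\cdot)\le u_0\le w^+(0,\cdot),\qquad w^-(t,x)=u(t,x)=w^+(t,x).
\end{equation}

Consider the rescaled solutions $w_n^\pm(s,y)=nw^\pm(s/n,y/n)$ on $[0,nt]$. The singular time is $0$ for $w_n^-$ and $nt$ for $w_n^+$. Within time $n^{1/3}$ of it, $h^n-w_n^\pm$ changes w.o.p.\ by $O(n^{1/3})$ on the relevant spatial range, by Lemma \ref{lem:graph}\,(ii). We cut the rest of $[0,nt]$ at the distances $d_j=(1+c)^jn^{1/3}$ from the singular time. The piece between $d_j$ and $d_{j+1}$ has length at most $cd_j$, and the solution is regular at scale $cd_j$ on it. Thus (\ref{scales}) holds.

We apply (\ref{iter}) to $h^n-w_n^+$ and to $w_n^--h^n$. By (\ref{sandwich}), w.o.p.,
\[
 |H_n(t,x)-u(t,x)|\le\sup_{|y|\le\Lambda+C}|H_n(0,y)-u_0(y)|+Cn^{-5/9+\eps/2}\log n .
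\]
No constant depends on $u_0$, $t$ or $x$. A union bound over $(t,x)\in n^{-1}\Z^2$, together with Lemma \ref{lem:graph}\,(ii), makes the estimate uniform in $t\le\tau$ and $|x|\le\Lambda$. \qed

\subsection{Proof of Theorem \ref{thm:diff}}\label{sec:diff}

\emph{Step 1: smooth directions.} Let $g\in C_c^2(\R)$ and $u^\delta=\cS(u_0+\delta g)$. For small $\delta>0$ the slopes of $u_0+\delta g$ lie in $I$. If $u_0$ satisfies Assumption \ref{ass:smooth}, then so does $u_0+\delta g$, with $\kappa/2$ in place of $\kappa$. We claim that, for $t>0$,
\begin{equation}\label{gateaux}
 \lim_{\delta\downarrow0}\frac{u^\delta(t,x+\delta\xi)-u(t,x)}{\delta}=\dot\cS g(t,x,\xi).
\end{equation}

Under Assumption \ref{ass:concave}, the maximum in (\ref{HL2}) can be restricted to a compact set of $y$ that does not depend on $\delta$. Uniformly on this set,
\[
 G(t,x+\delta\xi-y)=G(t,x-y)+\delta\xi\,\rho^*\Big(\frac{x-y}t\Big)+o(\delta).
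\]
Since $\rho_0$ stays away from the endpoints of $I$, the monotonicity used after (\ref{HL2}) is strict. So the maximizers for $\delta=0$ are exactly the points $x-tf'(\rho)$ with $\rho\in I(t,x)$. Now (\ref{gateaux}) follows from Lemma \ref{lem:max}.

Under Assumption \ref{ass:smooth}, the feet of the characteristics of $u^\delta$ and $u$ through a given point differ by $O(\delta)$. Hence $e=u^\delta-u$ satisfies $\partial_xe=O(\delta)$, and therefore $\partial_te+f'(\partial_xu)\,\partial_xe=O(\delta^2)$. Integration along a characteristic of $u$ gives $e(t,x)=\delta g(x-tf'(\partial_xu(t,x)))+O(\delta^2)$. Also $u^\delta(t,x+\delta\xi)=u^\delta(t,x)+\delta\xi\,\partial_xu(t,x)+O(\delta^2)$. This proves (\ref{gateaux}).

In both cases $|u^\delta-u|\le\delta\|g\|_\infty$. By dominated convergence, the functions
\[
 t\longmapsto\delta^{-1}\int\varphi'(x)\,(u^\delta-u)(t,x)\,dx
\]
converge pointwise on $[0,\tau]$ to $\int\varphi'(x)\,\dot\cS g(t,x,0)\,dx$. The $L^1$-contraction property of entropy solutions \cite{Kru} states that $\|\partial_x(u^\delta-u)(t,\cdot)\|_{L^1}\le\delta\|g'\|_{L^1}$. By (\ref{HJ}), the functions above are thus Lipschitz in $t$ with a common constant. So they converge uniformly.

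\emph{Step 2: general directions.} Fix $\Lambda$, and take $\Lambda'$ from Theorem \ref{thm:rate}, with $\kappa/2$ in place of $\kappa$. We may assume that $\Lambda'\ge\Lambda+\tau\max_I|f'|$. Given $\alpha>0$, choose $g\in C_c^2(\R)$ with $|g-v|\le\alpha$ on $[-\Lambda',\Lambda']$. We apply Theorem \ref{thm:rate} to the profiles $u_0+g/r_n$, with $q=2$ and with $\eps$ so small that $r_nn^{-5/9+\eps}\to0$. The Borel--Cantelli lemma gives, almost surely,
\[
 \limsup_{n\to\infty}\ \sup_{t\le\tau,\ |x|\le\Lambda}r_n\big|H_n(t,x)-u^{1/r_n}(t,x)\big|\le\alpha .
\]
Moreover $|\dot\cS g-\dot\cS v|\le\alpha$ for $|x|\le\Lambda$. We combine these bounds with Step 1, and let $\alpha\downarrow0$ and then $\Lambda\uparrow\infty$ along sequences. This yields (i) and (ii). \qed

\appendix

\section{Standard tools}\label{app}

\begin{lemma}\label{lem:graph}
There are constants $c_0,C$ such that the following hold w.o.p.\ in $N$, simultaneously for all initial data:
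\begin{itemize}
 \item[(i)] Two height functions that agree at time $0$ on $[-c_0N,c_0N]\cap\Z$ agree on $[0,N]\times[-N,N]$.
 \item[(ii)] $|h(t,x)-h(s,x)|\le C(|t-s|+\log^2N)$ whenever $s,t,|x|\le N^2$.
\end{itemize}
\end{lemma}

\begin{proof}
A disagreement can spread only along a chain of successive rings with overlapping intervals. The expected number of such chains of length $k$ that start at a given site and end before time $N$ is at most $(CN)^k/k!$. This gives (i). Part (ii) follows from Poisson tail bounds for the number of rings whose intervals contain a given bond.
\end{proof}

The next lemma is the equivalence of ensembles; see \cite{DF} and \cite[Appendix 2]{KL}. For the exclusion process, the conditional expectation in it equals $m(1-m)|B|/(|B|-1)$.

\begin{lemma}\label{lem:ens}
Let $J\subset(0,K)$ be compact. There is $C<\infty$ such that, for every finite $B\subset\Z$, all distinct $x,y\in B$, and every $m\in J$ with $m|B|\in\Z$,
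\[
 \Big|E_\rho\Big[b(\eta(x),\eta(y))\,\Big|\,\sum_{z\in B}\eta(z)=m|B|\Big]-E_m\big[b(\eta(x),\eta(y))\big]\Big|\le\frac C{|B|}.
\]
\end{lemma}

We also use the following consequence of the Feynman--Kac formula; see \cite[Appendix 1, Section 7]{KL}. It is obtained by differentiating the squared $L^2(\nu_\rho)$-norm of the Feynman--Kac evolution, and it does not require reversibility.

\begin{lemma}\label{lem:FK}
Let $\eta_0$ have law $\nu_\rho$. Let $F_s(\eta)$, $s\le t$, be continuous in $s$ and depend on a fixed finite set of sites. Then
\[
 \log\ex\Big[\exp\int_0^tF_s(\eta_s)\,ds\Big]\le\int_0^t\sup_\psi\big\{E_\rho[F_s\psi^2]+E_\rho[\psi\cL\psi]\big\}\,ds,
\]
where the supremum runs over local functions $\psi$ with $E_\rho[\psi^2]=1$.
\end{lemma}

The last lemma is Danskin's rule for the derivative of a maximum. The same rule produces the derivative of the risk functionals in \cite{KSZ}.

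\begin{lemma}\label{lem:max}
Let $F,g$ be continuous functions on a compact metric space, and let $F_\delta=F+\delta g+o(\delta)$ uniformly as $\delta\downarrow0$. Then $(\sup F_\delta-\max F)/\delta$ converges to the maximum of $g$ over the set of maximizers of $F$.
\end{lemma}

\begin{proof}
We may drop the term $o(\delta)$. Evaluating at the maximizers of $F$ gives the lower bound. If $y_\delta$ maximizes $F+\delta g$, then the quotient is at most $g(y_\delta)$, and every limit point of $y_\delta$ maximizes $F$. This gives the upper bound.
\end{proof}

\end{document}
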